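\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{The largest Fano index of $1/l$-lc Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{cor}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}
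\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\begin{abstract}
In every dimension and for every large integer $l$, we determine the largest
Fano index of a Fano variety with $1/l$-lc singularities, and the values close
to it. Among $\Q$-factorial varieties of Picard number one, a single weighted
projective space attains the maximum.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The canonical class of a singular Fano variety can be highly divisible as a
Weil divisor. We use graded rings to find the exact limit of this divisibility
in arbitrary dimension, for $1/l$-lc singularities with $l$ large, and to
identify the extremal varieties (Theorem~\ref{main}). The ground field is $\C$.

\begin{definition}
A normal projective variety $X$ is \emph{Fano} (resp.\ \emph{weak Fano}) if
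$-K_X$ is $\Q$-Cartier and ample (resp.\ nef and big). For $0<\eps\le1$, it is
\emph{$\eps$-lc} if all its log discrepancies are at least $\eps$.
\end{definition}

\begin{definition}
The \emph{Fano index} of an $\eps$-lc weak Fano variety is
\[
f(X):=\max\{m\in\Z_{>0}\mid -K_X\sim_\Q mA\text{ for an integral Weil divisor }A\}.
\]
\end{definition}

For $\Q$-factorial terminal Fano 3-folds of Picard number one, Suzuki \cite{Su}
proved that the index lies in $\{1,\dots,11,13,17,19\}$, and that index $19$
forces the Hilbert series of $\PP(3,4,5,7)$. Prokhorov \cite{Pr} excluded $10$
and showed that index $19$ characterizes $\PP(3,4,5,7)$. Jiang and Liu \cite{JL}
found the optimal bound $66$ for canonical weak Fano 3-folds. In higher
dimension $f(X)$ is bounded in terms of $\dim X$ and $\eps$ by Birkar \cite{Bi},
and Wang \cite{Wa} conjectured the maximum for $\eps=1$; see \cite{Li} for
weighted projective spaces. For volumes and log canonical thresholds, the
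optimal order in $\eps$ was found by Bie, Du and Yu \cite{BDY}.

Fix $n\ge2$ and a positive integer $l$. As in \cite{Am2}, put
\[
U_1=l,\qquad U_{i+1}=U_i(U_i+1),\qquad U=U_n .
\]
For coprime positive integers $b_1,b_2$ with sum $p$, put
\[
\PP_{b_1,b_2}:=\PP\Bigl(b_1,\,b_2,\,\frac{pU}{U_{n-1}+1},\dots,\frac{pU}{U_1+1}\Bigr).
\]
Let $\mathcal B$ be the set of pairs of coprime integers $b_1,b_2\le U$, both
prime to $l$, with $b_1+b_2\ge2U-l^{1/3}$. Let $\varpi$ be the least prime not
dividing $l$.

\begin{thm}\label{main}
For each $n\ge2$ there is an effectively computable $l_0(n)$ such that the
following holds for all integers $l\ge l_0(n)$. Let $X$ be a $1/l$-lc weak Fano
$n$-fold.
\begin{enumerate}
\item[(1)] Either $f(X)<U(2U-l^{1/3})/l$, or $f(X)=U(b_1+b_2)/l$ for some
$(b_1,b_2)\in\mathcal B$. In particular,
\[
f(X)\le \frac{U\,(2U-1-\varpi)}{l}.
\]
\item[(2)] If $X$ is $\Q$-factorial, $\rho(X)=1$ and $f(X)\ge U(2U-l^{1/3})/l$,
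then $X\simeq\PP_{b_1,b_2}$ for some $(b_1,b_2)\in\mathcal B$. The only such $X$
attaining the bound in $(1)$ is $\PP_{U-1,\,U-\varpi}$.
\item[(3)] For each $(b_1,b_2)\in\mathcal B$, the variety $\PP_{b_1,b_2}$ is a
$1/l$-lc Fano $n$-fold of Fano index $U(b_1+b_2)/l$. The bound in $(1)$ is attained.
\end{enumerate}
\end{thm}

For all $\eps\le1$ we also prove $f(X)\le C_n\eps^{-(2^n-1)}$ with a computable
$C_n$ (Corollary~\ref{rough}). We do not obtain the exact maximum for small $l$.
In particular Wang's conjecture, which is the case $l=1$, is not settled here,
and we do not recover the numbers $19$ and $66$.

The proof has two stages. The first is a rough estimate. It imitates the use of
Minkowski's theorem for lattice simplices \cite{Pi,Av}, with the successive
minima of Ambro and Ito \cite{AI} in place of barycentric coordinates. It also
shows that the graded ring of a nearly extremal variety has, after a finite
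cover, a derivation of negative degree. The second stage is an exact induction
on the dimension, passing to the kernel of this derivation. The device which
makes Minkowski's theorem available on non-toric varieties is proved in the
appendix.

\section{Preliminaries}

We prepare three tools: an extension lemma for top forms, graded rings of Fano
orbifolds, and successive minima.

Let $K$ be a function field over $\C$. A \emph{divisorial valuation} is
$u=c\ord_E$ with $c\in\Q_{>0}$. It is \emph{integral} if $c\in\Z$. For a
rational top form $\omega$ put $u(\omega)=c(1+\ord_E\omega)$. This number is
unchanged by finite extensions of $K$. We write $K_\Q=K^*\otimes\Q$
multiplicatively. A \emph{$\Q$-form} is an element of $K_\Q$ times a top form.

A \emph{weight} is a finite nonempty set $\Gamma\subset K_\Q$. Products and
nonnegative rational powers of weights are taken elementwise. Put
$|\Gamma|=\max_{\gamma\in\Gamma}|\gamma|$, $u(\Gamma)=\min_{\gamma\in\Gamma} u(\gamma)$ and
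\[
\cH(\Gamma)=\Bigl\{\omega\Bigm|\int|\omega|^2/|\Gamma|^2<\infty\Bigr\}
=\{\omega\mid u(\omega)>u(\Gamma)\text{ for all divisorial }u\}.
\]
These conditions can be checked on one log resolution. Hence $\cH(\Gamma)$ is
finite dimensional, and it contains every form which is holomorphic on a Zariski
open set and has finite integral. Also, a given member of $\cH(\Gamma)$ lies in
$\cH(\gamma^\theta\Gamma)$ for fixed $\gamma$ and small $|\theta|$.

\begin{thm}[\cite{Oh}]\label{OT}
Let $W$ be a Stein manifold and $\psi$ a plurisubharmonic function on it. Let
$Z$ be a closed submanifold of codimension $d$ on which the holomorphic
functions $z_1,\dots,z_d$ vanish. For each holomorphic top form $\eta$ on $Z$
with $\int_Z|\eta|^2e^{-\psi}<\infty$, there is a holomorphic top form $\omega$
on $W$, equal to $dz\wedge\eta$ along $Z$, with
\[
\int_W|\omega|^2e^{-\psi}(1+|z|^2)^{-d-1}\le C_d\int_Z|\eta|^2e^{-\psi}.
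\]
The constant $C_d$ depends only on $d$.
\end{thm}

Let $\Phi$ be a subvariety of a smooth model of $K$, with regular parameters
$y_1,\dots,y_d$ at its generic point. Fix a total order on the group $\Z^d$ for
which the basis vectors are positive. The \emph{leading term}
$\ini(g)=sy^\alpha$, $s\in\C(\Phi)^*$, of a function regular along $\Phi$ is the
smallest term of its expansion in $y$. This extends multiplicatively to $K_\Q$.
If $\eta$ restricts to a nonzero top form on $\Phi$, put
$\ini(g\,dy\wedge\eta)=\ini(g)\,dy\wedge\eta|_\Phi$. We regard leading terms as
living on $\Phi\times(\C^*)^d$.

\begin{lemma}\label{lead}
Let $\eta$ be a nonzero top form on $\Phi$. If
$y^\alpha dy\wedge\eta\in\cH(\ini\Gamma)$, then this form is the leading term of
a member of $\cH(\Gamma)$. In particular $\dim\cH(\Gamma)\ge\dim\cH(\ini\Gamma)$.
\end{lemma}

\begin{proof}
As $\cH(\Gamma)$ is finite dimensional, we can choose $w\in\Z_{>0}^d$ such that
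the leading term of each member of $\Gamma$ and of $\cH(\Gamma)$ is its part of
lowest $w$-weight. Take a small affine open set $W$ meeting $\Phi$, and put
\[
\mathcal W=\{(P,z,\zeta)\in W\times\C\times(\C^*)^d\mid y_j(P)=z^{w_j}\zeta_j\}.
\]
This is smooth and affine. Its fibre over $z=0$ is $(\Phi\cap W)\times(\C^*)^d$,
and its other fibres are open in $W$. For $\gamma\in\Gamma$ with leading
exponent $\beta$, the function $z^{-\la w,\beta\ra}\gamma$ restricts to
$\ini\gamma$ on $z=0$. Remove from $\mathcal W$ the zeros and poles of these
functions; for small $W$ they miss $z=0$. The logarithm of the maximum of their
absolute values is then plurisubharmonic.

Use twice this logarithm as $\psi$, and extend $\zeta^\alpha d\zeta\wedge\eta$
from $z=0$ by Theorem~\ref{OT}. By averaging we may take the extension to be an
eigenvector for the circle action which rotates $z$ and fixes $P$. It is then
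$z^{-\la w,\alpha+\mathbf 1\ra}dz\wedge\omega$, where $\mathbf 1=(1,\dots,1)$
and $\omega$ is a form on an open subset of $W$. By Fubini's theorem
$\omega\in\cH(\Gamma)$, and its part of lowest weight is the given form. The
last assertion follows because $\cH(\ini\Gamma)$ is spanned by eigenvectors of
the compact torus.
\end{proof}

For a $\Q$-divisor $A$ on $X$, let $m_P$ be the denominator of its coefficient
at a prime divisor $P$, and put $\Delta=\sum(1-1/m_P)P$.

\begin{definition}
A \emph{Fano cone} is a graded ring
$R=\bigoplus_{k\ge0}H^0(X,\lfloor kA\rfloor)\chi^k$, where $A$ is an ample
$\Q$-divisor, $(X,\Delta)$ is projective and klt, and $-(K_X+\Delta)\sim_\Q qA$
with $q\in\Q_{>0}$. We call $(X,\Delta)$ its \emph{base} and $q$ its \emph{index}.
\end{definition}

Every finitely generated normal positively graded domain whose degrees generate
$\Z$ is the ring of some ample $\Q$-divisor \cite{Dz}. It is a Fano cone exactly
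when its spectrum is klt. Choose a $\Q$-form $\omega_X$ with divisor
$-\Delta-qA$. Then $\omega=\chi^q\omega_X\wedge\dlog\chi$ has degree $q$, and has
no zeros or poles on $\Spec R$. If $R$ is Gorenstein, we take $\omega$ to be an
honest form, and $q\in\Z$. We call $R$ \emph{$\Q$-factorial} if $\Cl(R)$ is
finite, that is, if $X$ is $\Q$-factorial with $\rho(X)=1$.

Let $Y\supset\Spec R$ be the projective cone and $H$ its divisor at infinity,
so that $H^0(Y,kH)=R_{\le k}$. The log discrepancy on $Y$ is
$a_Y(u)=u(\omega)+(q+1)u(H)$. For a $\C^*$-invariant $u$, let $\bar u$ be its
restriction to $\C(X)$, and let $j(u)$ be the minimum of $u(g)/\deg g$ over
nonconstant homogeneous $g\in R$. If $D_g\sim_\Q(\deg g)A$ is the divisor of $g$
on $X$, then $u(g)=\bar u(D_g)+j(u)\deg g$. It follows that the log discrepancy
$a_X(u)$ of $\bar u$ on $(X,\Delta)$ satisfies
\begin{equation}\label{disc}
a_X(u)=u(\omega)-qj(u),\qquad a_Y(u)=a_X(u)+\max\{qj(u),-j(u)\}.
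\end{equation}
Applying this on an equivariant resolution, we see that $Y$ is $\eps$-lc if
the base is $\eps$-lc and $q\ge1$.

A $\Q$-factorial $R$ has a Galois cover $\tilde R=\bigoplus_{D\in\Cl(R)}R(D)$,
\'etale in codimension one, on which all divisors of $R$ become principal. After
its grading is multiplied by a positive integer, $\tilde R$ is a Gorenstein Fano
cone of index $\tilde q\ge q$. By \eqref{disc}, its base is $\eps$-lc if that of
$R$ is.

Finally, put $r=\dim Y$ and let $x\in Y$ be very general. Let $B_x(t)$ be the
common zero locus of all $g\in R_{\le k}$, $k\ge1$, with $\ord_xg>kt$. The
\emph{successive minima} are
\[
\lambda_i=\sup\{t\mid\dim_xB_x(t)<i\},\qquad 0<\lambda_1\le\dots\le\lambda_r .
\]
They are numbered in the opposite order in \cite{AI}.

\begin{thm}[{\cite[Sections 2, 3]{AI}, \cite[Proposition 2.3]{EKL}}]\label{minima}
\leavevmode
\begin{enumerate}
\item[(1)] The $\lambda_i$ do not depend on the very general point, and
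$\prod\lambda_i\le H^r\le r!\prod\lambda_i$.
\item[(2)] If $t>t_0$, then each $g\in R_{\le k}$ with $\ord_xg>kt$ vanishes to
order at least $k(t-t_0)$ along each component of $B_x(t_0)$ through $x$.
\end{enumerate}
\end{thm}

\section{Fano indices of $1/l$-lc Fano varieties}

This section contains the proof of Theorem~\ref{main}. The symbols $\lesssim$
and $O(\cdot)$ hide computable constants which depend only on the dimension,
and ``large'' means larger than such a constant.

We begin with the rough estimate. Let $N$ be an effective, big and semiample
$\Q$-divisor on a normal projective variety $F$. We say that $\gamma\in\C(F)_\Q$
has \emph{$N$-height at most $k$} if $\dv\gamma+kN\ge0$. Let $L_k$ be the space
of rational functions of $N$-height at most $k$. Let $\Theta_N$ be a weight
with $u(\Theta_N)=-u(N)$ for all $u$, for instance the $k$-th roots of a basis
of $L_k$ with $|kN|$ free. Put
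\[
T_N(u)=\sup\{u(\gamma)+u(N)\mid\gamma\text{ has $N$-height at most }1\}.
\]

\begin{definition}\label{adm}
Let $F$ be smooth, $\omega_F$ a top form and $\kappa\in\Q\cap[0,1]$. We call
$(F,N,\omega_F,\kappa)$ \emph{$\eps$-admissible} if:
\begin{enumerate}
\item[(a)] $L_1$ contains a transcendence basis of $\C(F)$;
\item[(b)] there is a top form $\Omega$ with $\cH(\Theta_N^k)\subset L_{k+1}\Omega$
for all $k\ge0$;
\item[(c)] $a_F(u):=u(\omega_F)+\kappa u(N)\ge\eps$ for all integral divisorial $u$.
\end{enumerate}
\end{definition}

The following estimate, in the spirit of Birkar's bound for log canonical
thresholds \cite{Bi}, is proved in the appendix.

\begin{thm}\label{thr}
If $(F,N,\omega_F,\kappa)$ is $\eps$-admissible and $\dim F=m\ge1$, then
$T_N(u)\lesssim\eps^{-m}(N^m)\,a_F(u)$ for every divisorial $u$.
\end{thm}

Up to Corollary~\ref{rough}, $R$ is a Gorenstein Fano cone with $\eps$-lc base
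of dimension $n\ge2$, and $r=n+1$. Pull-backs of $H$ are again called $H$.

\begin{lemma}\label{thin}
Let $0\le m\le n$ and $d=r-m$. Assume $m=0$ or $\lambda_{m+1}>2\lambda_m$. Then
there are a resolution $F$ of an $m$-dimensional subvariety through a very
general point of $Y$, and parameters $y_1,\dots,y_d$ along this subvariety, with
the following properties.
\begin{enumerate}
\item[(1)] $H^m\cdot F\lesssim\lambda_1\cdots\lambda_m$.
\item[(2)] With $\omega_F=(\omega/dy)|_F$, we have $u(\omega_F)+(q+1)u(H)\ge\eps$
for all integral divisorial valuations $u$ of $\C(F)$.
\item[(3)] For the graded lexicographic order, there are $\gamma_j\in\C(Y)_\Q$
with $\ini\gamma_j=s_jy_j$, such that $\gamma_j$ and $s_j$ have $H$-height at
most $c_j$, and $c:=\sum c_j\lesssim1/\lambda_{m+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z\ni x$ be an $m$-dimensional component of $B_x(\lambda_{m+1}/2)$. For
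$j=r,\dots,m+1$ in turn, choose members of $R_{\le k}$ of order greater than
$3k\lambda_j/4$ at $x$ which meet properly at $x$. By Theorem~\ref{minima}(2)
they have order at least $k\lambda_j/4$ along $Z$. B\'ezout's theorem gives
\begin{equation}\label{bez}
(H^m\cdot Z)\,\lambda_{m+1}\cdots\lambda_r\lesssim H^r .
\end{equation}
By countability of the Hilbert scheme, such subvarieties form a covering
family. Cutting down its parameter space, we get a smooth projective $Y^+$,
generically finite over $Y$ and fibred over a $d$-fold, whose very general fibre
$F$ resolves such a $Z$. Now (1) follows from \eqref{bez} and
Theorem~\ref{minima}(1).

Let $y_j$ be local coordinates on the $d$-fold. Only their classes modulo the
square of the ideal of $F$ matter in (2) and (3), so they can also be represented
in $\C(Y)$. The crepant boundary on $Y^+$ has coefficients at most $1-\eps$, and
we may assume that it has simple normal crossings. The same holds for its
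restriction to $F$. This is (2).

Let $\ell_j$ be the supremum of $\alpha_j/k$ over the leading exponents $\alpha$
of members of $R_{\le k}$. The normal bundle of $F$ in $Y^+$ is trivial, so their
leading coefficients are sections of $kH$ on $F$. Counting sections gives
$H^r\lesssim(H^m\cdot F)\prod\ell_j$. Hence
$\prod\ell_j\gtrsim\lambda_{m+1}\cdots\lambda_r$.

Since $F$ is very general, a member of $R_{\le k}$ with leading exponent $\alpha$
moves in a holomorphic family having that exponent along the nearby fibres. If
$\alpha_i>0$, differentiation in the $i$-th parameter lowers $\alpha_i$ by one.
Thus $\ell_j$ is approached by functions with leading monomial a power of
$y_j$. Such functions, for distinct $j$, have tangent cones which meet properly
at a very general point of $F$. So the $i$-th smallest $\ell_j$ is at most
$\lambda_{m+i}$. Together with the bound for the product, this gives
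$\ell_j\gtrsim\lambda_{m+1}$ for all $j$. Take for $\gamma_j$ a root of one of
these functions.
\end{proof}

\begin{lemma}\label{lift}
In Lemma~\ref{thin}, let $\gamma\in\C(Y)_\Q$ have $H$-height at most $k'$ and
leading term $s_0y^\beta$. Let $\alpha\in\Z^d$ satisfy
$\rho:=\alpha+\mathbf 1-\beta\in(0,3)^d$. If $k\ge0$ and
$0\ne\eta\in\cH(s_0\prod s_j^{\rho_j}\cdot\Theta_H^k)$ on $F$, then there is
$h\in R$ with
\[
\ini h=y^\alpha\eta/\omega_F,\qquad\deg h+q<3c+k+k'.
\]
\end{lemma}

\begin{proof}
Put $\Gamma=\gamma\,\Theta_H^k\prod\{1,\gamma_j\}^3$. For $0<\rho<e$ we have
\begin{equation}\label{int}
\int_\C|y|^{2\rho-2}\max(1,|sy|)^{-2e}\,|dy|^2=\mathrm{const}\cdot|s|^{-2\rho}.
\end{equation}
So $y^\alpha dy\wedge\eta\in\cH(\ini\Gamma)$. By Lemma~\ref{lead} it is the
leading term of some $h\omega\in\cH(\Theta_H^{3c+k+k'})$. Testing this condition
on the prime divisors of $Y$ gives $h\in R$ and the bound on $\deg h$.
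\end{proof}

\begin{prop}\label{rec}
There is an integer $s\ge q+1$ with $1\le s\lambda_1\lesssim1$ such that
$R_{\le s}$ contains a transcendence basis, and such that the numbers
$\mu_i=s\lambda_i$ satisfy
\[
\min(s,\mu_{m+1})\lesssim\eps^{-m}\mu_1\cdots\mu_m\qquad(1\le m\le n).
\]
\end{prop}

\begin{proof}
Apply Lemma~\ref{lift} with $m=0$ and $\gamma=1$, taking for $\alpha$ the basis
vectors. We get $q\lesssim1/\lambda_1$, and a transcendence basis
$x_1,\dots,x_r\in R$ of degrees $\lesssim1/\lambda_1$.

Let $m\ge1$. The inequality is trivial unless $\lambda_{m+1}>2\lambda_m$, so take
$F$ as in Lemma~\ref{thin}. We claim that $(F,sH,\omega_F,(q+1)/s)$ is
$\eps$-admissible if $s\lambda_1$ is large. Only (b) needs proof. We may assume
that $x_1,\dots,x_m$ are coordinates at a general point of $F$.
Lemma~\ref{lead} at this point shows that
$\cH(\prod s_j^2\cdot\{1,x_1,\dots,x_m\}^{m+1})\ne0$ on $F$. So
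Lemma~\ref{lift} gives $h_0\in R$ of degree $\lesssim1/\lambda_1$ with
$\ini h_0=Jy_1\cdots y_d$ for some $J\in\C(F)^*$. Given $\eta\in\cH(\Theta_H^k)$
on $F$, apply Lemma~\ref{lift} to $J\eta$, with $\alpha=0$ and
$\gamma=h_0^{1-\theta}$ for small $\theta>0$. It shows that $J\eta/\omega_F$ has
$H$-height at most $k+3c+\deg h_0$. This is (b) with $\Omega=\omega_F/J$.

Next we claim that $a_F(u)\le(3c+1)T_H(u)$ for some $u$. Suppose not. Let $k$ be
a sufficiently big integer, and let $h\in R_{\le k}$ be nonzero on $F$. For all $u$,
\[
u(h\omega_F)-\sum u(s_j)+(k+q-3c)u(H)\ge a_F(u)-(3c+1)T_H(u)>0 .
\]
By Lemma~\ref{lift} with $\gamma=1$ and $\alpha=0$, some member of $R_{\le k-1}$
agrees with $h$ on $F$. Thus the restriction of $R$ to $F$ is finite
dimensional, which is absurd.

Theorem~\ref{thr} now gives $s/(3c+1)\lesssim\eps^{-m}s^m(H^m\cdot F)$. We
conclude by Lemma~\ref{thin}(1) and (3).
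\end{proof}

One more inequality is needed, in which the grading saves a power of $\eps$. It
too is proved in the appendix.

\begin{prop}\label{last}
Put $V=s^rH^r$.
\begin{enumerate}
\item[(1)] We have $s\lesssim\eps^{-n}V\max(\eps,q/s)^{n-1}$.
\item[(2)] If $q\lambda_r>4r$, then $s\mu_r\lesssim\eps^{-n}V$.
\end{enumerate}
\end{prop}

\begin{cor}\label{rough}
We have $q\lesssim\eps^{-(2^n-1)}$ and $\min(q,1/\lambda_2)\lesssim\eps^{-(2^n-2)}$.
In particular $f(X)\lesssim\eps^{-(2^n-1)}$ for every $\eps$-lc weak Fano
$n$-fold $X$.
\end{cor}

\begin{proof}
By Proposition~\ref{rec} and induction on $m$, either
$s\lesssim\eps^{-(2^{n-1}-1)}$ and we are done, or
$\mu_i\lesssim\eps^{-(2^{i-1}-1)}$ for all $i\le n$. In the second case
$\mu_2\lesssim1/\eps$, and $P:=\eps^{-n}\mu_1\cdots\mu_n$ satisfies
$P/\mu_2\lesssim\eps^{-(2^n-2)}$ and $\eps^{-n}V\lesssim P\mu_r$.

If $q\lambda_r>4r$, then $s\lesssim P$. So $q\lesssim P$ and
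$1/\lambda_2=s/\mu_2\lesssim P/\mu_2$. Otherwise $q/s\lesssim1/\mu_r$, and
\[
q\lesssim s/\mu_r\lesssim P\max(\eps,1/\mu_r)\lesssim P/\mu_2 .
\]
For the last assertion, pass to the anticanonical model of $X$, and then to the
cyclic cover on which $K_X+f(X)A\sim0$. The ring of $A$ there is a Gorenstein
Fano cone of index $f(X)$ with $\eps$-lc base.
\end{proof}

We turn to the optimal estimate. From now on $\eps=1/t$, where $t$ is a large
real number.

\begin{lemma}\label{der}
Let $R$ be a $\Q$-factorial Fano cone with $1/t$-lc base of dimension $n\ge2$
and with $q\ge t^{2^n-1}$. Then $\tilde R$ has a homogeneous derivation
$\partial$ which has no zeros in codimension one and is an eigenvector of the
Galois group. Its degree $-d$, in the grading of $R$, satisfies $q-d\lesssim q/t$.
In particular $d>0$, so $\partial$ is locally nilpotent.
\end{lemma}

\begin{proof}
In this proof $Y$, $H$ and $\lambda_i$ refer to $\tilde R$. By
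Corollary~\ref{rough}, $1/\lambda_2\lesssim\tilde q/t$. Let
$\sigma_1\ge\dots\ge\sigma_r$ be the Harder--Narasimhan slopes of $T_Y$, counted
with multiplicity and normalized so that $H$ has slope $1$. Their sum is
$\tilde q+1$. We show that $\sigma_2\lesssim1/\lambda_2$, by an argument with
jets as in \cite{RC,BM}.

Assume $\sigma_2>0$. Let $\cG$ be the term of the filtration formed by the
slopes $\ge\sigma_2$. It has rank at least $2$, and it is a foliation because
$\mu_{\min}(\wedge^2\cG)>\mu_{\max}(T_Y/\cG)$. Outside codimension two, the
bundles of jets of $kH$ along the leaves have graded pieces
$\mathrm{Sym}^i\cG^*(kH)$, whose slopes are at most $k-i\sigma_2$. The subsheaf
generated by $H^0(Y,kH)$ has nonnegative degree. Let $V_k$ be the restriction of
$H^0(Y,kH)$ to the leaf through $x$, filtered by the order at $x$. It follows
that the mean order on $V_k$ is at most $k/\sigma_2$.

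Suppose that $0\ne g\in V_k$ has order at least $k\theta$. For big and divisible
$i$, the subspace $g^iV_{ik}\subset V_{2ik}$ has relative dimension at least
$2^{-r}+o(1)$, and its members have order at least $ik\theta$. Hence
$\theta\le2^{r+1}/\sigma_2$. So $B_x(2^{r+1}/\sigma_2)$ contains the leaf, and
$\lambda_2\le2^{r+1}/\sigma_2$.

Therefore $\tilde q+1-\sigma_1\lesssim\tilde q/t$, and the maximal destabilizing
subsheaf has rank one. It is invariant under $\C^*$ and the Galois group. So on
$\Spec\tilde R$ it is the pull-back of a divisorial sheaf of $R$, and is generated
by one homogeneous derivation $\partial$. A vector field of degree $-e$ vanishes
along $H$ to order $e$ or $e+1$. For $\partial$ this order is $\sigma_1$, which
gives the bound on $d$.
\end{proof}

The next lemma bounds the singularities of the base of a conic bundle; compare
\cite{HJL}. Its first step is the root formula of Jiao, in the form of
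\cite[Section 3]{BDY}.

\begin{lemma}\label{conic}
Let $K_0$ be a function field with a $\Q$-form $\omega_0$. Let
$\psi=\prod(z-z_i)^{m_i}\in K_0(z)_\Q$, where the $z_i$ are distinct and algebraic
over $K_0$, $0<m_i<1$, $\sum m_i=1+\alpha$ and $1/t\le\alpha<1$. Either let
$\beta=1$, or assume that $\alpha+\beta<1$ and that $0$ is a root with exponent
$1-\beta$. Suppose that
\[
a(u):=u(dz\wedge\omega_0/\psi)\ge1/t
\]
for all integral divisorial $u$. Then $a(u)\ge1/(t^2(\alpha+\beta))$ for every
divisorial $u$ whose restriction $u'$ to $K_0$ is an integral divisorial valuation.
\end{lemma}

\begin{proof}
Extend $u$ to a splitting field. Let $w_{e,\rho}$ be the Gauss extension of $u'$
giving $z-e$ the value $\rho$. Choose $i$ for which $\rho=u(z-z_i)$ is greatest.
Then $u$ and $w_{z_i,\rho}$ agree on all $z-z_j$, and
$u(dz\wedge\omega_0)\ge\rho+u'(\omega_0)$. So $a(u)\ge a(w_{z_i,\rho})$.

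Give $z_j$ the mass $m_j$. The left derivative of $a(w_{e,\rho})$ in $\rho$ is one
minus the mass of the disc $\{u'(z-e)\ge\rho\}$. The total mass is less than $2$,
so the discs of mass greater than $1$ form a chain. Thus the minimum $a_0$ of
$a$ over the extensions of $u'$ is attained at the smallest of these discs, say
at $w_{e,\rho_0}$. In particular $a_0>0$.

This disc is stable under the decomposition group, and it contains the mean of
the roots lying in it. Since $K_0$ is dense in the decomposition field, we may
take $e\in K_0$. If $\beta<1$, the disc contains $0$, and we take $e=0$. The
slopes of $a(w_{e,\rho})$ then lie in $[-\alpha,\beta]$. For integers $k>0$ and
$m$, the valuation $kw_{e,m/k}$ is integral. Hence
\[
1/t\le\max\{ka_0+\beta(m-k\rho_0),\ ka_0-\alpha(m-k\rho_0)\}.
\]
Together with $\alpha\ge1/t$, this shows that at no nonzero $(k,m)\in\Z^2$ are
both linear forms smaller than $1/t$ in absolute value. By Minkowski's theorem
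their determinant $a_0(\alpha+\beta)$ is at least $1/t^2$.
\end{proof}

\begin{prop}\label{desc}
In Lemma~\ref{der}, put $R'=R\cap\ker\partial$, and let its degrees generate
$k\Z$, $k>0$. With its grading divided by $k$, the ring $R'$ is a $\Q$-factorial
Fano cone, of index $q'$ say, with base of dimension $n-1$. There is a number
$\alpha$ with $k/t\le\alpha\lesssim1/t$ such that this base is $1/t'$-lc and
\[
t'=t^2(1+\alpha)/k,\qquad q\le(1+1/\alpha)\,kq'.
\]
\end{prop}

\begin{proof}
Let $K'$ and $\tilde K'$ be the fraction fields of $R'$ and $\ker\partial$. Since
$\partial$ is locally nilpotent, $\tilde R\otimes_{\ker\partial}\tilde K'$ is a
polynomial ring in one variable. A nontrivial automorphism of finite order of
the affine line has a fixed point, whereas $\tilde R/R$ is \'etale in codimension
one. So the Galois group acts faithfully on $\tilde K'$. By descent,
$R\otimes_{R'}K'=K'[x]$, and we may take $x$ homogeneous.

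Let $E$ be the valuation $-\deg_x$, and put $\tau=-j(E)=\max\deg_xg/\deg g$. As
$\partial^{\deg_xg}g\ne0$, we have $\tau\le1/d$. The form $\omega$ has no zeros
or poles on $\Spec K'[x]$, so $E(\omega)=-1$. Put
\[
\alpha:=a_X(E)=q\tau-1\le q/d-1\lesssim1/t .
\]
Let $K_0$ be the degree zero part of $K'$. Then $\C(X)=K_0(z)$, where $z$ is
$x^k$ times a homogeneous element of $K'$. Thus $\bar E=k\ord_{z=\infty}$, which
gives $\alpha\ge k/t$. The finite places of the $z$-line are divisors on $X$, and
the part of $\Delta$ supported on them is $(1-1/k)\{z=0\}$.

Since $\alpha<1$, there is a model of $X$ of Fano type on which $\bar E$ is a
divisor. The ring $R'$ is defined in $R$ by $\bar E(D_g)\ge\tau\deg g$. So it is
the ring of a $\Q$-divisor on this model, and it is finitely generated
\cite[Corollaries 1.3.2, 1.4.3]{BCHM}. It is normal, as $R'=R\cap K'$. For the
same reason every prime divisor $P$ of $\Spec R'$ is dominated by a prime divisor
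$D$ of $\Spec R$. If $D$ is any prime divisor not dominating $\Spec R'$, then a
multiple of $D$ is cut out by a unit of $K'[x]$, hence by an element of $R'$. So
these $D$ correspond bijectively to the $P$, and $\Cl(R')$ is a torsion group.
Let $e_P$ be the ramification index of $D$ over $P$.

Let $\omega'$ be the $\Q$-form without zeros or poles on $\Spec R'$, and let
$kq'$ be its degree. Its pull-back is $h$ times the contraction of $\omega$ with
$\partial$, where $h\in K'_\Q$ has divisor $\sum(1-1/e_P)P$. Thus
$kq'=q-d+\deg h$, that is,
\begin{equation}\label{defect}
kq'-\frac{\alpha}{1+\alpha}\,q=\deg h+\Bigl(\frac1\tau-d\Bigr).
\end{equation}
Both terms on the right are nonnegative. This proves the inequality for $q$.

Let $(X',\Delta')$ be the pair attached to $R'$. Take a general
$M\sim_\Q qA$ such that $(X,\Delta+M)$ is $1/t$-lc. On a resolution of
$X\dashrightarrow X'$ its crepant boundary is effective on the generic fibre
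$\PP^1$. So the canonical bundle formula applies, and the moduli part is nef on
high models of $X'$ \cite[Theorem 2.7]{Am1}. By Lemma~\ref{conic}, with
$(\alpha/k,1/k)$ in place of $(\alpha,\beta)$, the discriminant has
coefficients at most $1-1/t'$ on all models.

Let $P$ be a prime divisor of $X'$, with coefficient $1-1/m_P$ in $\Delta'$. The
corresponding $\ord_D$ has $a_X=1$, and restricts to $e_Pm_P\ord_P$ on $K_0$.
So the discriminant on $X'$ is at least $\Delta'$. As $X'$ is $\Q$-factorial, the
negativity lemma, applied to the moduli part, shows that $(X',\Delta')$ is
$1/t'$-lc.
\end{proof}

Let $U_n(t)$ be the polynomial defined like $U_n$, with $U_1(t)=t$, and put
\[
Q_n(t)=2U_n(t)^2/t .
\]
This is a polynomial with nonnegative coefficients, no constant term and leading
term $2t^{2^n-1}$. It satisfies $Q_n(t)=(t+1)Q_{n-1}(t^2+t)$.

\begin{cor}\label{ratio}
Let $R$ be a $\Q$-factorial Fano cone with $1/t$-lc base of dimension $n\ge1$.
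Put $\theta=q/Q_n(t)$. Then $\theta\le1$. If $\theta>1/2$, then moreover:
\begin{enumerate}
\item[(1)] for $n=1$, $R$ is a polynomial ring whose generators have coprime
degrees at most $t$;
\item[(2)] for $n\ge2$, Proposition~\ref{desc} applies, and
$\theta\le\theta'/\sqrt{t\alpha}$, where $\theta'=q'/Q_{n-1}(t')$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $n=1$, so that $X=\PP^1$. If $\Delta$ has three points, their orders form a
Platonic triple, and $q\le2$. Otherwise there are at most two points, of orders
$b_1,b_2\in[1,t]$. Then $\deg A=e/(b_1b_2)$ for a positive multiple $e$ of
$\gcd(b_1,b_2)$, and $q=(b_1+b_2)/e\le2t$. If $q>t$, then $e=1$, and the toric
ring $R$ is freely generated in degrees $b_1,b_2$.

Let $n\ge2$ and $\theta>1/2$. Since $kQ_{n-1}(z/k)\le Q_{n-1}(z)$,
Proposition~\ref{desc} gives $q\le\theta'\phi(\alpha)$, where
\[
\phi(\alpha)=(1+1/\alpha)\,Q_{n-1}\bigl(t^2(1+\alpha)\bigr).
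\]
We have $\phi(1/t)=Q_n(t)$, and
$\alpha\phi'/\phi\le(2^n\alpha-1)/(1+\alpha)\le-1/2$ for $\alpha\lesssim1/t$.
This proves (2). Since $t'\ge t$, the inequality $\theta\le1$ follows by
induction on $n$.
\end{proof}

\begin{prop}\label{struct}
Let $l$ be a large integer and $L=l^{1/3}$. Let $R$ be a $\Q$-factorial Fano
cone with $1/l$-lc base of dimension $n\ge2$ and with $q\ge U(2U-L)/l$. Then $R$
is the weighted polynomial ring defining $\PP_{b_1,b_2}$, for coprime
$b_1,b_2\le U$ with $b_1+b_2\ge2U-L$.
\end{prop}

\begin{proof}
Iterate Proposition~\ref{desc}. We get cones
$R=R^{(1)}\supset\dots\supset R^{(n)}$, with parameters
$t_i,q_i,\theta_i$ $(i\le n)$ and $\alpha_i,k_i$ $(i<n)$, where $t_1=l$. By
Corollary~\ref{ratio},
\[
1-\frac L{2U}\le\theta_1\le\dots\le\theta_n\le1,\qquad
k_i\le t_i\alpha_i\le\theta_1^{-2}\le1+\frac{2L}U .
\]
So $k_i=1$ and $t_{i+1}=t_i(t_i+t_i\alpha_i)$. It follows that $t_i\ge U_i$ and
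\begin{equation}\label{near}
\frac{t_i}{U_i}=1+O\Bigl(\frac L{lU}\Bigr),\quad
U_i\alpha_i=1+O\Bigl(\frac LU\Bigr),\quad
\frac{U_iq_i}{2U^2}=1+O\Bigl(\frac LU\Bigr).
\end{equation}
In particular $t_n<U+1$. So $R^{(n)}$ is freely generated in coprime degrees
$b_1,b_2\le U$, with sum $p=2\theta_nt_n\ge2U-L$.

We argue by descending induction on $i$. Assume that $R'=R^{(i+1)}$ is freely
generated in degrees $b_1,b_2$ and $pU/(U_j+1)$, $i<j<n$. All these degrees are at
least $U-L$. Since $1/(U_j+1)=1/U_j-1/U_{j+1}$, their sum is $q'=pU/U_{i+1}$. We
use the notation of the proof of Proposition~\ref{desc} for $R^{(i)}$.

\smallskip
\textit{$1$. The ring $R^{(i)}$ is a polynomial ring over $R'$.}
By \eqref{near}, the left side of \eqref{defect} is $O(UL/l^2)$, so it is less
than $U/10$. If some $e_P$ were greater than $1$, we would have
$\deg h\ge(U-L)/2$. Thus all $e_P$ equal $1$, and $\ker\partial$ is \'etale over
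$R'$ in codimension one. By purity and the simple connectedness of affine space,
$\tilde K'=K'$. The Galois group acts faithfully on $\tilde K'$, so it is
trivial. Hence $\partial$ is a derivation of $R^{(i)}$, and we may assume that
$\partial x=1$ and $\omega=dx\wedge\omega'$.

Choose a homogeneous $g\in R^{(i)}$ with $\deg_xg=m>0$ and $\deg g=m/\tau$. Its
top coefficient $g_0=\partial^mg/m!\in R'$ has degree $m(1/\tau-d)<mU/10$. So its
ordinary degree as a polynomial is less than $m/2$, and $|g_0|^{-4/m}$ is locally
integrable on $\Spec R'$. Let $\Gamma'$ consist of $1$ and the generators of
$R'$. Put $\Gamma=\{1,g^{1/m}\}^3\Gamma'^{\,k}$ with $k$ sufficiently big. Taking
leading terms along $E$, we have $x\,dx\wedge\omega'\in\cH(\ini\Gamma)$ by
\eqref{int}. Lemma~\ref{lead} gives $x_i\omega\in\cH(\Gamma)$ with $\ini x_i=x$.
Since $\Gamma$ consists of roots of elements of $R^{(i)}$, we have
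$x_i\in R^{(i)}$. Thus $\partial x_i=1$, and we may replace $x_i$ by its component
of degree $d$. Therefore $R^{(i)}=R'[x_i]$ and $\alpha_i=q'/d$.

\smallskip
\textit{$2$. We have $d=pU/(U_i+1)$.}
Write $v=U_i$, $b=b_1$ and $e=vq'-d\in\Z$. We must show that $e=0$. We have
$v\alpha_i=1+e/d$. So \eqref{near} gives $|e|/d\lesssim L/U$ and
$|e|\lesssim UL/l$.

Choose $k\in\Z$ with $kp\equiv-1\pmod b$. Give each generator of $R'$ of degree
$a$ the value $\lceil ka/b\rceil$. The excess over $ka/b$ is $0$ for $a=b_1$, is
$1/b$ for $a=b_2$, and is $U/((U_j+1)b)$ for the others. The sum of the excesses
is $a_0=U/(v(v+1)b)$. Similarly
\[
\delta:=\lceil kd/b\rceil-kd/b=\frac1b\Bigl(\frac U{v+1}+m\Bigr)
\quad\text{for an integer }m\equiv ke\pmod b .
\]
Give $x_i$ the value $\lceil kd/b\rceil$ or $\lceil kd/b\rceil-1$. By
\eqref{disc}, the two resulting monomial valuations have log discrepancies
\[
a_0+\delta=\frac{U/v+m}b,\qquad
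a_0+\alpha_i(1-\delta)\le\frac1v\Bigl(1-\frac mb+\frac{|e|}d\Bigr).
\]
Both are at least $1/t_i$. By \eqref{near} the first gives $m\ge-O(L/l)$, so
$m\ge0$. The second gives
\begin{equation}\label{mb}
m\le O(L/l)+b|e|/d ,
\end{equation}
so $m\lesssim L$. Now $e\equiv-mp\equiv m(b_1-b_2)\pmod b$, and both ends are
smaller than $b/2$ in absolute value. Hence $e=m(b_1-b_2)$ and $|e|\lesssim L^2$.
Since $d\gtrsim U^2/(v+1)\ge lU$, the inequality \eqref{mb} now gives
$m\lesssim L^2/l$. So $m=0$ and $e=0$.
\end{proof}

It remains to check the examples. They are modelled on those of Wang \cite{Wa}
and Ambro \cite[Example 6.3]{Am2}.

\begin{prop}\label{ex}
Let $l\ge1$, and let $b_1,b_2\le U$ be coprime positive integers with sum $p$.
The weighted polynomial ring defining $\PP_{b_1,b_2}$ is a Fano cone of index
$pU/l$ with $1/l$-lc base. We have $\Delta=0$ if and only if $b_1$ and $b_2$ are
prime to $l$.
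\end{prop}

\begin{proof}
The sum of the degrees is $q=pU/l$, because
\begin{equation}\label{sum}
\sum_{i<n}\frac1{U_i+1}+\frac1U=\frac1l .
\end{equation}
It suffices to test monomial valuations. Let one of them take the integer values
$w',w''$ on the generators of degrees $b_1,b_2$, and $w_i$ on that of degree
$pU/(U_i+1)$. Let $W$ be the sum of all the values, and $j$ the least ratio of
value to degree. Suppose $W-qj<1/l$, that is, $j>(lW-1)/(pU)$. By integrality,
\[
(U_i+1)w_i\ge lW,\qquad U(w'+w'')\ge lW .
\]
By \eqref{sum} these are all equalities. Put $J=w'+w''$. Then
$pw'>(J-1/U)b_1\ge Jb_1-1$, so $pw'\ge Jb_1$. Likewise $pw''\ge Jb_2$, and again
equality must hold. So the values are proportional to the degrees, and the
valuation is trivial on the base.

Finally, $U=l\prod_{i<n}(U_i+1)$, and the numbers $U_i+1$ are pairwise coprime. So
the last $n-1$ degrees have greatest common divisor $pl$. Hence the weights are
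well formed exactly when $b_1$ and $b_2$ are prime to $l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $-K_X\sim_\Q fA$ with $f=f(X)$, and assume $f\ge U(2U-l^{1/3})/l$. If $X$ is
$\Q$-factorial with $\rho(X)=1$, apply Propositions~\ref{struct} and~\ref{ex} to
the ring of $A$, which has $\Delta=0$. We get $X\simeq\PP_{b_1,b_2}$ and
$f=U(b_1+b_2)/l$, with $(b_1,b_2)\in\mathcal B$.

In general, run a $K$-MMP on a small $\Q$-factorialization of $X$. It preserves
the relation $-K\sim_\Q fA$ and the $1/l$-lc property, and it ends with a Mori
fibre space. The general fibre is a $1/l$-lc Fano variety of Fano index at least
$f\ge l^{2^n-1}$. It is not $\PP^1$, and by Corollary~\ref{rough} it has dimension
$n$. So the previous paragraph applies to it.

The two least positive integers prime to $l$ are $1$ and $\varpi$, and $l$ divides
$U$. Hence $b_1+b_2\le2U-1-\varpi$ on $\mathcal B$, with equality only for
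$\{U-1,U-\varpi\}$. Every prime factor of $\varpi-1$ divides $U$, so these two
numbers are coprime. Also $\varpi=O(\log l)$, so they form a pair in $\mathcal B$.
This proves (1) and (2), and (3) follows from Proposition~\ref{ex}.
\end{proof}

\begin{rem}
If we allow $\Delta\ne0$, Propositions~\ref{struct} and~\ref{ex} show that, for
large $l$, the largest index of a $\Q$-factorial Fano cone with $1/l$-lc base is
$U(2U-1)/l$. At $l=1$ this formula gives $6,66,3486,\dots$ for $n=2,3,4,\dots$,
which are the values in Wang's conjecture.
\end{rem}

We leave two problems open.

\smallskip
\emph{Question $1$.} Does $f(X)\le U(2U-1)/l$ hold for every $l\ge1$?

\smallskip
\emph{Question $2$.} Does Theorem~\ref{main}(2) hold for Fano varieties which are
not assumed to be $\Q$-factorial of Picard number one?

\section{Appendix: Rounding of valuations}

Here we prove Theorem~\ref{thr} and Proposition~\ref{last}. Let
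$(F,N,\omega_F,\kappa)$ be $\eps$-admissible of dimension $m$. Write $K=\C(F)$,
$\Theta=\Theta_N$, $T=T_N$ and $a=a_F$. Heights are $N$-heights. By (b) and (c),
$\omega_F/\Omega\in L_2$. Since
$dg_1\wedge\dots\wedge dg_m\in\cH(\{1,g_1,\dots,g_m\}^{m+1})$, we also have
\begin{equation}\label{jac}
(dg_1\wedge\dots\wedge dg_m)/\Omega\in L_{(m+1)k+1}\qquad(g_1,\dots,g_m\in L_k).
\end{equation}
Put $k_0=4m+6$. The integers $k_1\le k_2\le k_3$ below depend only on $m$.

\begin{lemma}\label{mono}
Let $0\ne\sigma\in L_{k_0}$ and $\gamma\in K_\Q$, with $\sigma\gamma^2$ of height
at most $k_0$. Suppose that $a(u)\ge u(\gamma)$ for all divisorial $u$, with
equality exactly for the multiples of $v=\ord_E$. Then $L_{k_1}$ contains a
transcendence basis $\varphi_1,\dots,\varphi_m$ such that $v$ is monomial on
$\C(\varphi)$.
\end{lemma}

\begin{proof}
We take leading terms along $E$. Put $\Gamma_0=\sigma\Theta^\kappa\{1,\gamma^2\}$,
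which has height at most $k_0+1$. By \eqref{int}, integrating
$|\ini(\sigma\omega_F)|^2/|\ini\Gamma_0|^2$ over the factor $\C^*$ gives at most a
constant times the residue along $E$ of the measure
$|\omega_F|^2/|\gamma\Theta^\kappa|^2$. This residue has finite mass, since $E$ is
the only log canonical place. So $\cH(\ini\Gamma_0)\ne0$.

Let $d(k)$ be the transcendence degree of the field generated by the leading
terms of $L_k$. We need $d(k_1)=m$. Let $k\ge k_0+2$ and $p=2mi$, and suppose that
$d(pk)=d(k)=d<m$. It suffices to bound $i$ in terms of $m$, since then $d(k)$
reaches $m$ after at most $m$ multiplications of $k$ by a constant.

Choose $g_1,\dots,g_d\in L_k$ with algebraically independent leading terms, and a
basis $B$ of $L_{pk}$ with linearly independent leading terms. Put
\[
\Gamma=\Gamma_0\,B^{1/p}\prod_j\{1,g_j\}^2 .
\]
By (b), $\cH(\Gamma)\subset L_{2mk}\Omega$.

Let $\Phi\subset E\times\C^*$ be a component of a general fibre of
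$(\ini g_1,\dots,\ini g_d)$, with parameters $y_j=\ini g_j-\mathrm{const}$. By
Fubini's theorem we may assume that there is $0\ne\eta\in\cH(\ini\Gamma_0|_\Phi)$.
The members of $\ini B$ are algebraic over $\C(y)$, so their expansions along
$\Phi$ have constant coefficients. After a linear change, which does not affect
$\cH(\ini\Gamma)$, they have distinct leading exponents $\beta\in\Z^d$. By
Lemma~\ref{lead} along $\Phi$, each $y^{\lfloor\beta/p\rfloor}dy\wedge\eta$ is the
leading term of a member of $\cH(\ini\Gamma)$. Using Lemma~\ref{lead} along $E$
as well, we get
\[
\dim L_{pk}\le p^d\dim\cH(\ini\Gamma)\le p^{m-1}\dim L_{2mk}.
\]

On the other hand, the Hilbert function of a nondegenerate $m$-fold in
$\PP^{e-1}$ is at least $(e-m)\binom{i+m-1}m$ in degree $i$, as one sees by
cutting with general hyperplanes. By (a) this gives
$\dim L_{pk}\ge i^m\dim L_{2mk}/(m+1)!$. Hence $i\le(m+1)!\,(2m)^{m-1}$.
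\end{proof}

Now fix any transcendence basis $\varphi_1,\dots,\varphi_m\in L_{k_1}$, and put
$J=d\varphi/\Omega$. Let $\Sigma$ be the set of real valuations of $K$ which are
monomial on $\C(\varphi)$, and put $w(u)=(u(\varphi_j))_j$. The subsets of
$\Sigma$ where $|w(u)|\le\mathrm{const}$ are compact for pointwise convergence,
because $u(g)$ is bounded in terms of the minimal polynomial of $g$.

Let $\cN$ be the set of valuations $\nu\colon K^*\to\Q^m$, for all total orders on
the group $\Q^m$, which take $\varphi_j$ to the $j$-th basis vector. The value
group $M_\nu$ is a lattice. We say that $\nu$ \emph{refines} $u\in\Sigma$ if
$u=\la w(u),\nu\ra$ and $w(u)$ is nondecreasing for the order. Since extensions of
valuations are conjugate, $u$ has a refinement for each such order.

Given $\nu\in\cN$ and finitely many functions, take a log resolution of their
divisors and those of the $\varphi_j$. The centre of $\nu$ is a point, with
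coordinates $z_1,\dots,z_m$ in which these functions are units times monomials.
The $\nu(z_i)$ form a basis of $M_\nu$, and $\nu$ is the leading exponent. After
multiplying the $z_i$ by analytic units, we may assume that the $\varphi_j$ are
monomials. This has two consequences.
\begin{enumerate}
\item[(i)] For $w\in\R^m$, the derivation
$\partial_w=\sum w_j\varphi_j\,\partial/\partial\varphi_j$ multiplies the monomial
of exponent $\alpha\in M_\nu$ by $\la w,\alpha\ra$. Let $g'=\partial_wg-eg$ with
$e\in\R$. If $\la w,\nu(g)\ra\ne e$, then $\nu(g')=\nu(g)$. In any case $g'=0$ or
$\la w,\nu(g')\ra\ne e$.
\item[(ii)] Suppose that the order compares the linear form $w$ first and $\xi$
second. For fixed $k$ and small $\theta>0$, some member of $\Sigma$ agrees with
$\la w+\theta\xi,\nu\ra$ on $L_k$. Indeed, apply the above to a basis of $L_k$ with
distinct values, and take the monomial valuation in $z$.
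\end{enumerate}

\begin{lemma}\label{root}
Let $\nu\in\cN$, let $\gamma$ have height at most $1$, and let $\alpha\in M_\nu$
satisfy $\beta:=\alpha-\nu(\gamma)\in[0,1)^m$. For each rational $\theta\in(0,1)$
there is $h\in K^*$ with $\nu(h)=\alpha$, $Jh\in L_{k_2}$ and
\[
u(h)\ge u(\gamma)+\la w(u),\beta\ra-\theta\sum|u(\varphi_j)|
\quad\text{for all divisorial }u\in\Sigma .
\]
\end{lemma}

\begin{proof}
Put $\Gamma=\gamma\prod\varphi_j^{\beta_j+1}\{\varphi_j^\theta,\varphi_j^{-\theta}\}$.
It has height at most $3mk_1+1$; let $k_2=3mk_1+2$. At the centre of $\nu$, the
monomial of exponent $\alpha$ times $\ini(d\varphi)$ lies in $\cH(\ini\Gamma)$.
Lemma~\ref{lead} gives $h\,d\varphi\in\cH(\Gamma)$ with $\nu(h)=\alpha$. Now use
(b), and the equality $u(d\varphi)=\sum u(\varphi_j)$ for $u\in\Sigma$.
\end{proof}

Note that $J\in L_{k_2}$ by \eqref{jac}. So the lemma shows that $\nu(L_{k_2})$
generates $M_\nu$. It also shows that the norm
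\[
\|\xi\|_\nu:=\sup\{|\la\xi,\nu(g)\ra|/k\mid0\ne g\in L_k,\ k\ge1\}
\]
on $\R^m$ satisfies
\begin{equation}\label{norm}
\|\xi\|_\nu\lesssim\max\{|\la\xi,\nu(g)\ra|\mid0\ne g\in L_{k_2}\}.
\end{equation}
The Okounkov body of $N$ contains $0$ and has volume $N^m/m!$ with respect to
$M_\nu$ \cite{KK}. By the Rogers--Shephard and Mahler inequalities, the unit ball
of $\|\cdot\|_\nu$ has volume $\gtrsim1/N^m$ with respect to the dual lattice
$M_\nu^\vee$. Put $\nu(\omega_F)=\nu(\omega_F/\dlog\varphi)$. Since
$\omega_F/\dlog\varphi=(\omega_F/\Omega)\varphi_1\cdots\varphi_m/J$, we have
$|\la\xi,\nu(\omega_F)\ra|\lesssim\|\xi\|_\nu$.

\begin{lemma}\label{round}
There is $\delta_0>0$, depending only on $m$, with the following property. Let
$\nu$ refine $u\in\Sigma$, with $w=w(u)$ rational. Let $0\ne w'\in M_\nu^\vee$
satisfy $\|w'-w\|_\nu\le\delta\le\delta_0$. Then there is an integral divisorial
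$u'\in\Sigma$ with
\[
w(u')=w',\qquad u'(\omega_F)=\la w',\nu(\omega_F)\ra,\qquad
u'(g)\ge u(g)-O(k\delta)\quad(g\in L_k).
\]
\end{lemma}

\begin{proof}
Put $\xi=w'-w$. For $g\in K^*$ put $e(g)=\la w',\nu(g)\ra\in\Z$ and
$c(g)=\la\xi,\nu(g)\ra$. By \eqref{jac} we can choose $k_3$ such that $Jg$ and
$J\partial_{w'}g$ lie in $L_{k_3}$ for all $g\in L_{k_2}$. Let $I$ be the set of
$\theta\in[0,1]$ for which some $u_\theta\in\Sigma$ satisfies
\begin{equation}\label{path}
u_\theta(g)=e(g)-(1-\theta)c(g)\qquad(0\ne g\in L_{k_3}).
\end{equation}
Then $0\in I$, and $I$ is closed by compactness. For small $\delta_0$, the number
$e(g)$ in \eqref{path} is the integer nearest to $u_\theta(g)$.

Let $\theta\in I$ with $\theta<1$. Choose a refinement $\nu'$ of $u_\theta$ whose
order compares $w+\theta\xi$ first and $\xi$ second. We claim that
\begin{equation}\label{same}
\la w',\nu'(g)\ra=e(g)
\end{equation}
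for $0\ne g\in L_{k_2}$. If not, put $g'=\partial_{w'}g-e(g)g$. By (i) for $\nu'$,
we have $g'\ne0$ and $u_\theta(Jg')=u_\theta(Jg)$. Taking nearest integers gives
$e(g')=e(g)$. This contradicts (i) for $\nu$.

Since $w'-(w+\theta\xi)=(1-\theta)\xi$, for $g\in L_{k_3}$ the equality
\eqref{same} is equivalent to $\la\xi,\nu'(g)\ra=c(g)$. So the claim and
\eqref{norm} give $w'\in M_{\nu'}^\vee$ and $\|\xi\|_{\nu'}\lesssim\delta$. For
$g\in L_{k_3}$, both sides of \eqref{same} are therefore integers within
$O(\delta)$ of $u_\theta(g)$. Thus \eqref{same} holds on all of $L_{k_3}$. By (ii),
$I$ contains all numbers slightly greater than $\theta$.

Hence $1\in I$, and we put $u'=u_1$. Its values on $L_{k_2}$ are integers and
generate its value group. So $u'$ is integral, and the first two assertions
follow from \eqref{path}. For the last one, note that $w\ne0$, since otherwise the
integers $e(\varphi_j)$ would all vanish. So $u$ is divisorial. Apply
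Lemma~\ref{root} to $\gamma=g^{1/k}$ and a refinement of $u'$. It gives
\[
u(\gamma)-u'(\gamma)\le u(h)-u'(h)+\la\xi,\beta\ra+\theta\sum|w_j|
\le O(\delta)+\theta\sum|w_j|
\]
for arbitrarily small $\theta>0$.
\end{proof}

We shall use Minkowski's theorem in the following form. Let $B$ be an open
symmetric convex set, contained in the ball of radius $\delta$ for some norm. If
$B+[-\theta_0,\theta_0]v$ contains no nonzero lattice point, then
\begin{equation}\label{mink}
\mathrm{vol}(B)\cdot\max(1,\theta_0\|v\|/\delta)\lesssim1,
\end{equation}
because this set contains at least $\max(1,\theta_0\|v\|/\delta)$ disjoint
translates of $B$.

\begin{proof}[Proof of Theorem~\ref{thr}]
By (a) we have $N^m\ge1$, so we may assume $T(u)>3a(u)$. We first find
$\sigma\in L_{k_0}$ with
\begin{equation}\label{sig}
u(\sigma)+k_0u(N)\le k_0T(u)/2,
\end{equation}
by Demailly's approximation argument \cite{De}. Let $x_1,\dots,x_m\in L_1$ be a
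transcendence basis. Take an affine open set on which $x$ is \'etale and the
members of $\Theta$ have no poles. Apply Theorem~\ref{OT} to a point $P$ of it,
with $z=x-x(P)$ and $e^{\psi}=|\Theta|^{2(3m+4)}$. The function $1+|z|^2$ is at
most a constant times $|\Theta|^2|\Theta(P)|^2$. It follows that an orthonormal
basis $\omega_i$ of $\cH(\Theta^{4m+5})$ satisfies
$\sum|\omega_i/dx|^2\ge\mathrm{const}\cdot|\Theta|^{2(2m+3)}$ at all such $P$. So
$u(\omega_i/dx)\le-(2m+3)u(N)$ for some $i$. Put $\sigma=\omega_i/\Omega$. Since
$dx/\Omega\in L_{m+2}$, the left side of \eqref{sig} is at most
$u(dx/\Omega)+(2m+3)u(N)\le(2m+3)T(u)$, as required.

Choose $g\in K_\Q$ of height at most $1$ with $u(g)+u(N)>5T(u)/6$, and put
$\gamma=g\sigma^{-1/k_0}$. Then $u(\gamma)>T(u)/3$. Let $t$ be the greatest number
such that $a(u')\ge tu'(\gamma)$ for all $u'$. Then $0<t<3a(u)/T(u)<1$. Since $N$ is
big, the usual tie-breaking allows us to perturb $g$ so that equality holds only
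for the multiples of one divisorial valuation $v$. Lemma~\ref{mono} applies to
$\sigma$ and $\gamma^t$. So $v\in\Sigma$ for a suitable $\varphi$. Let $\nu$ refine
$v$. Then $a(v)=tv(\gamma)\le2t\|w(v)\|_\nu$, and hence
\[
T(u)/a(u)\le6\|w(v)\|_\nu/a(v).
\]

Let $\delta$ be a small constant times $\eps$, let $B$ be the open ball of radius
$\delta$, and let $\theta_0=\eps/(2a(v))$. Suppose that
$B+[-\theta_0,\theta_0]w(v)$ contains $0\ne w'\in M_\nu^\vee$. By symmetry we may
assume that $w'-\theta w(v)\in B$ for a rational $\theta\in[0,\theta_0]$.
Lemma~\ref{round}, applied to $\theta v$, gives an integral $u'$ with
$u'(\omega_F)\le\theta v(\omega_F)+O(\delta)$ and $u'(N)\le\theta v(N)+O(\delta)$.
Then $a(u')\le\eps/2+O(\delta)<\eps$, contrary to (c). So \eqref{mink} holds. It
reads $\|w(v)\|_\nu/a(v)\lesssim\eps^{-m}N^m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{last}]
A resolution of $Y$, with $N=sH$, $\omega_F=\Omega=\omega$ and $\kappa=(q+1)/s$,
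is $\eps$-admissible. For (1), let $v$ be the trivial valuation, $\theta_0=0$, and
$\varphi$ a homogeneous transcendence basis in $R_{\le s}$.

For (2), take $g\in R_{\le k}$ of order greater than $k\lambda_r/2$ at a smooth
point. Its log canonical threshold there is less than $2r/(k\lambda_r)$. Move the
point to the vertex by the $\C^*$-action. Then $g$ degenerates to its top
homogeneous part $g_0$, and by inversion of adjunction the same bound holds for
the threshold of $g_0$ on $\Spec R$. Let $t$ be the threshold of
$D=D_{g_0}/\deg g_0$ on $(X,\Delta)$. By \eqref{disc},
$\min(q,t)<2r/\lambda_r$. After tie-breaking, which changes $g_0$, we may assume
that $t<4r/\lambda_r<q$ and that $(X,\Delta+tD)$ has a single log canonical place
$\bar v$. Let $v$ be its invariant extension with $j(v)=0$. By \eqref{disc},
Lemma~\ref{mono} applies to $v$ with $\sigma=1$ and $\gamma=g_0^{t/\deg g_0}$. Since
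$v$ is invariant, we may replace the $\varphi_j$ by suitable homogeneous
components. Put $\theta_0=\eps/(3a_X(v))$.

In both cases, choose a valuation $\nu_X$ of $\C(X)$ of rational rank $n$ which
refines $\bar v$ and is monomial in the degree zero monomials in $\varphi$. Let
$M_X$ be its value group, and put $\nu(g\chi^k)=(\nu_X(g),k)\in M:=M_X\oplus\Z$
for $g\in\C(X)^*$. We regard $v$ and $\deg$ as linear forms on $M$. For rational
$\theta\ge0$ and $\theta'$, the form $\theta v+\theta'\deg$ defines an invariant
valuation $u\in\Sigma$ with $a_X(u)=\theta a_X(v)$. Order $M$ by this form, then
by $\deg$, and then as $M_X$. This makes $\nu$ a refinement of $u$. Since $L_k$
is spanned by homogeneous elements, the norm $\|\cdot\|_\nu$ does not depend on
the order, and $\|\deg\|_\nu=s$.

Let $\delta$ be a small constant times $\min(1,\eps s/q)$ in case (1), and a small
constant times $\eps$ in case (2). Put
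\[
B=\{\xi\in M^\vee\otimes\R\mid\|\xi\|_\nu<\delta,\ |\la\xi,\nu(\omega)\ra|<\eps/3\}.
\]
Its volume is $\gtrsim\delta^n\eps/V$, and its chords in the direction $\deg$ have
lattice length at most $2\delta/s$. So its image $\bar B$ in $M_X^\vee\otimes\R$
has volume $\gtrsim\delta^{n-1}\eps s/V$.

Suppose that $\bar B+[-\theta_0,\theta_0]\bar v$ contains a nonzero point of
$M_X^\vee$. Up to sign, it lifts to some $w'\in M^\vee$ with
$w'-\theta v-\theta'\deg\in B$, where $\theta\in[0,\theta_0]$ and $\theta'$ are
rational. Apply Lemma~\ref{round} to the corresponding $u$. The valuation $u'$ is
$\C^*$-invariant, being one of the finitely many extensions of an invariant
valuation of $\C(\varphi)$. It is integral and nontrivial on $\C(X)$. Moreover
$u'(\omega)<u(\omega)+\eps/3$ and $j(u')\ge j(u)-O(\delta/s)$. By \eqref{disc},
\[
a_X(u')<\theta a_X(v)+\eps/3+O(\delta q/s)\le\eps ,
\]
which is impossible.

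So \eqref{mink} holds for $\bar B$, with the quotient norm. In case (1) it gives
$s\lesssim V/(\eps\delta^{n-1})$, as asserted. In case (2), comparing a power of
$g_0$ with a general element of $R$ of the same degree shows that
$\|\bar v\|\ge s\bar v(D)/2$. Since $a_X(v)=t\bar v(D)$, we get
$\theta_0\|\bar v\|/\delta\gtrsim s/t\gtrsim\mu_r$. Hence
$s\mu_r\lesssim\eps^{-n}V$.
\end{proof}

\end{document}
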